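\documentclass[a4paper]{article}
\usepackage{amsmath, amssymb, amsthm}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\begin{document}

\title{On the Pr\"ufer rank of products of finite groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
It is proved that the Pr\"ufer rank of a finite group $G=AB$ is at most $c(r(A)+r(B))$, where $r(A)$ and $r(B)$ are the Pr\"ufer ranks of the factors and $c$ is an absolute constant. This solves, for all primes $p$, the problem of a linear rank bound for products of two finite $p$-groups studied by Amberg and Kazarin. The same constant serves for products of any number of pairwise permutable subgroups.
\end{abstract}

\section{Introduction}

Suppose that a finite group $G$ has a factorization $G=AB$ with subgroups $A$ and $B$. The Pr\"ufer rank $r(G)$ is the least number $r$ such that every subgroup of $G$ can be generated by $r$ elements. It is known that $r(G)$ is bounded in terms of $r(A)$ and $r(B)$ (see \cite[Chapter 4]{AFG}).

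The group $G$ itself is generated by $r(A)+r(B)$ elements, and this suggests asking whether the bound for $r(G)$ can be taken to be linear. The essential case is that of $p$-groups, and the difficulty is that a subgroup of $G$ need not inherit any factorization. B.~Amberg and L.~S.~Kazarin obtained polynomial bounds for this case \cite{AK1,AK2}; an account of the problem is given in their survey \cite{AK3}. For abelian factors they related it to Eggert's conjecture on commutative nilpotent algebras, a proof of which was recently given by M.~Asgharzadeh and E.~Mahdavi \cite{AM}. That approach depends on the commutativity of the factors, and to our knowledge the general problem has remained open.

Our main result gives a positive answer with no restriction on the factors or on the primes involved. The constant does not even depend on the number of factors.

\begin{theorem}\label{Main}
There is an absolute constant $c$ such that every finite group $G=A_1A_2\cdots A_k$ with pairwise permutable subgroups $A_1,\dots,A_k$ satisfies
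$$r(G)\le c\,\bigl(r(A_1)+\dots+r(A_k)\bigr).$$
In particular, $r(G)\le c\,(r(A)+r(B))$ for every finite group $G=AB$.
\end{theorem}

Elementary abelian groups show that this is best possible apart from the value of $c$. The value given by the proof is effective but very large. The classification of finite simple groups enters only at the last step, through a theorem of Guralnick and Lucchini, and it is not needed for $p$-groups.

\begin{corollary}\label{Hol}
If $N$ is a finite group and $A$ is a transitive subgroup of its holomorph, then $r(N)\le 2c\,r(A)$. In particular, the rank of the additive group of a finite skew brace is at most $2c$ times the rank of its multiplicative group.
\end{corollary}

The proof of Theorem \ref{Main} rests on two facts about finite $p$-groups. The first is that the rank is determined, up to a constant factor, by the numbers of generators of the normal subgroups (Lemma \ref{normal}). The second is that a $p$-subgroup of $GL_n(p)$ of rank $r$ has order at most $p^{n/2+O(r)}$ (Theorem \ref{linear}). For the latter we need the following statement. It was asked for by L.~Pyber \cite{Pyb} and is listed as open in \cite{ES}, so we include a full proof.

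\begin{theorem}\label{section}
There is an absolute constant $c_1$ such that every finite $p$-group $G$ has an abelian section of order at least $|G|^{1/c_1}$.
\end{theorem}

All groups below are finite, and up to the proof of Theorem \ref{Main} they are $p$-groups for an arbitrary fixed prime $p$. None of the constants depends on $p$. We call $\ell(G)=\log_p|G|$ the length of $G$ and write $\ell(G:H)=\ell(G)-\ell(H)$ and $\alpha(G)=\ell(G/G')$. Clearly
\begin{equation}\label{alpha}
\alpha(H)\ge\alpha(G)-\ell(G:H)\quad\text{for every subgroup $H$ of $G$.}
\end{equation}
The maximum of $\alpha(H)$ over all subgroups $H$ of $G$ is denoted by $a(G)$, and the maximum over those with $\ell(G:N_G(H))\le t$ by $a_t(G)$. Thus $a_0(G)$ refers to the normal subgroups. The minimal number of generators of $G$ is $d(G)$, and $\nu(G)$ is the maximum of $d(N)$ over all normal subgroups $N$ of $G$. A $K$-module is a finite abelian $p$-group $U$ on which $K$ acts, and $U^m$ is the direct sum of $m$ copies of $U$. For $N\le K$ we put $[U,{}_0N]=U$ and $[U,{}_{i+1}N]=[[U,{}_iN],N]$.

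\section{Preliminary lemmas}

We begin with an observation of J.~G.~Thompson \cite{Tho}. His argument is repeated because the subgroup obtained has to be normal.

\begin{lemma}\label{Thompson}
If $X$ is a normal subgroup of a $p$-group $K$, then $X$ contains a normal subgroup $Y$ of $K$ of class at most $2$ with $\alpha(Y)\ge\alpha(X)$. In particular, $\ell(X:Y)\le\ell(X')$.
\end{lemma}

\begin{proof}
Let $Y$ be minimal among the normal subgroups of $K$ contained in $X$ with $\alpha(Y)\ge\alpha(X)$, and suppose that $\gamma_3(Y)\ne1$. Choose a normal subgroup $Z$ of $K$ of index $p$ in $\gamma_3(Y)$ and put
$$C=\{y\in Y\mid [Y',y]\le Z\},\qquad D=\{z\in Y'\mid [z,Y]\le Z\}.$$
These are normal subgroups of $K$. Commutation induces a non-degenerate pairing $Y'/D\times Y/C\to\gamma_3(Y)/Z$, so that $|Y:C|=|Y':D|>1$. Since $[Y,C,C]\le Z$, the three subgroups lemma gives $C'\le D$. Hence $\alpha(C)\ge\ell(C)-\ell(D)=\alpha(Y)$, contrary to the choice of $Y$.
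\end{proof}

The next lemma passes from arbitrary subgroups to normal ones. Its proof selects a canonical filtration by strict concavity, an idea familiar from Kempf's work on instability \cite{Kem}. We also use the following result of T.~J.~Laffey \cite{Laf} for odd $p$ and of J.~Gonz\'alez-S\'anchez and B.~Klopsch in general (see \cite[Section 3]{GK}): every $p$-group $H$ has a subgroup of class at most $2$ and order at least $p^{d(H)}$ whose exponent divides $p$ if $p$ is odd and divides $8$ if $p=2$.

\begin{lemma}\label{normal}
Every $p$-group $G$ satisfies $a(G)\le 6\,a_0(G)$ and $r(G)\le 18\,\nu(G)$.
\end{lemma}

\begin{proof}
By a weight function on $G$ we mean a map $\omega:G\to[0,\infty]$ which is infinite exactly at the identity and satisfies
$$\omega(xy^{-1})\ge\min\{\omega(x),\omega(y)\},\qquad \omega([x,y])\ge\omega(x)+\omega(y).$$
For the first inequality we use all weight functions and put $b=a_0(G)$. For the second we admit only those which also satisfy $\omega(x^p)\ge2\omega(x)$, and put $b=\nu(G)$. The two cases are treated together.

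The sets $G_s=\{x\mid\omega(x)\ge s\}$ are normal subgroups of $G$. If $n=\ell(G)$, there are numbers $w_1,\dots,w_n\ge0$, the weights of $\omega$, such that $\ell(G_s)$ is the number of indices $i$ with $w_i\ge s$. Put
$$\sigma(\omega)=\sum_{i=1}^n(2w_i-w_i^2)=\int_0^\infty(2-2s)\,\ell(G_s)\,ds.$$
This depends continuously on the finite values of $\omega$ and tends to $-\infty$ when the largest of them tends to infinity. Therefore it attains a maximum, which we denote by $\sigma(G)$.

We show that only one weight function attains the maximum. Let $\omega$ and $\omega^*$ both do so, with subgroups $G_s$ and $G^*_s$. For $s\ge0$ let $H_s$ be the product of the subgroups $G_u\cap G^*_v$ with $u,v\ge0$ and $u+v\ge2s$. Then $[H_s,H_t]\le H_{s+t}$. In the second case the abelian group $H_s/H_{2s}$ is moreover generated by elements of order at most $p$. Hence the subgroups $H_s$ belong to an admissible weight function $\bar\omega$.

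Two chains in a modular lattice generate a distributive sublattice \cite[Chapter III]{Bir}. The lattice of normal subgroups generated by the $G_s$ and $G^*_s$ can therefore be represented by subsets of $\{1,\dots,n\}$ in such a way that length becomes cardinality: each join-irreducible member $J$, with lower cover $J_0$, contributes $\ell(J:J_0)$ points. So the weights can be numbered in such a way that $G_s$ corresponds to $\{i\mid w_i\ge s\}$ and $G^*_s$ to $\{i\mid w^*_i\ge s\}$. Then $H_s$ corresponds to $\{i\mid w_i+w_i^*\ge2s\}$, whence
$$\sigma(\bar\omega)=\sigma(G)+\frac14\sum_{i=1}^n(w_i-w_i^*)^2 .$$
It follows that $w_i=w_i^*$ for all $i$, so that $G_s=G^*_s$ for all $s$ and $\omega=\omega^*$.

In particular, the maximizing weight function is invariant under all automorphisms. If $H$ is normal in $G$, then the maximizing function of $H$, extended by zero, is consequently an admissible weight function on $G$. Since all subgroups of $G$ are subnormal, we obtain
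$$\sigma(H)\le\sigma(G)\quad\text{for every subgroup $H$ of $G$.}$$

For $s>0$ the number of weights in the interval $[s,2s)$ is $\ell(G_s/G_{2s})\le b$. Each weight in $[1/2,2)$ contributes at most $1$ to $\sigma$, each weight in $[2^{-j-1},2^{-j})$ with $j\ge1$ at most $2^{1-j}$, and the remaining weights at most $0$. Thus $\sigma(G)\le4b$.

In the first case we apply Lemma \ref{Thompson} with $K=X$ to a subgroup $X$ with $\alpha(X)=a(G)$. This gives a subgroup $Y$ of class at most $2$ with $\ell(Y)\ge a(G)$. The values $1/2$ on $Y\setminus Y'$ and $1$ on $Y'\setminus\{1\}$ define a weight function on $Y$. Hence $\frac34a(G)\le\sigma(Y)\le4b$.

In the second case $G$ has a subgroup $E$ of class at most $2$ and exponent dividing $p^3$ with $\ell(E)\ge r(G)$. Put $E_0=E$ and $E_i=E^{p^i}(E')^{p^{i-1}}$ for $i\ge1$. This is a central series with elementary abelian factors, and $E_4=1$. The values $2^{i-3}$ on $E_i\setminus E_{i+1}$ define an admissible weight function on $E$. Hence $\frac{15}{64}r(G)\le\sigma(E)\le4b$, and both inequalities follow.
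\end{proof}

For vector spaces the following lemma is a weak form of Flanders' theorem on spaces of matrices of bounded rank \cite{Fla}. The invariance is obtained by a measuring argument of the kind used in \cite{CD}.

\begin{lemma}\label{bilinear}
Let $X$, $Y$, $Z$ be $K$-modules and $\beta:X\times Y\to Z$ a $K$-equivariant biadditive map with $\ell(\beta(X,y))\le d$ for all $y\in Y$. For a subgroup $X_1$ of $X$ put $h(X_1)=\ell(X:X_1)+\ell(\langle\beta(X_1,Y)\rangle)$. Then $h(X_1)\le4d$ for some $K$-submodule $X_1$ of $X$.
\end{lemma}

\begin{proof}
Since $h(X_1\cap X_2)+h(X_1+X_2)\le h(X_1)+h(X_2)$, the subgroups on which $h$ is minimal are closed under intersection, and the least of them is $K$-invariant. So we may disregard $K$.

The maps $\beta(\cdot,y)$ form an additive group $F$. Write $\rho(f)$ for the length of the image of a homomorphism $f$, and choose $f\in F$ with $e=\rho(f)$ maximal. We prove by induction on $e$ that $h(X_1)\le4e$ for some $X_1$, the case $e=0$ being trivial.

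For $g\in F$ let $\bar g:\ker f\to Z/f(X)$ be the induced map, and put $P=\ker g$ and $Q=\ker(f+g)$. Then $P\cap Q=\ker f\cap\ker g$, so that $\ell(X:P\cap Q)\ge e+\rho(\bar g)$. Moreover $g(P+Q)\le f(X)$, so that $\ell(X:P+Q)\ge\rho(\bar g)$. Therefore
$$2e\ge\rho(g)+\rho(f+g)=\ell(X:P\cap Q)+\ell(X:P+Q)\ge e+2\rho(\bar g).$$
Thus $\rho(\bar g)\le e/2$ for all $g\in F$. Induction applied to $\ker f\times Y\to Z/f(X)$ gives a subgroup $X_1$ of $\ker f$ with $h(X_1)\le 2e+\ell(X:\ker f)+\ell(f(X))=4e$.
\end{proof}

In the last lemma of this section $N$ is a normal subgroup of a $p$-group $K$, and $M$ ranges over the normal subgroups of $K$ contained in $N$. We consider two situations at once: either $U_i(M)=[U,{}_iM]$ for a fixed $K$-module $U$, or $U_i(M)=\gamma_{i+1}(M)$. In both of them commutation induces for each $i\ge1$ a $K$-equivariant biadditive map
\begin{equation}\label{pairing}
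M/M'\times U_{i-1}(M)/U_i(M)\longrightarrow U_i(M)/U_{i+1}(M).
\end{equation}

\begin{lemma}\label{dichotomy}
If $U_q(N)$ is trivial for some $q\ge 1$, and $d>0$, then one of the following holds:
\begin{itemize}
\item[1)] $\ell(N:M)+\ell(U_1(M))\le4qd$ for some $M$;
\item[2)] for some $M$, some $i\ge1$ and some $v\in U_{i-1}(M)$, the homomorphism $\varphi:M\to U_i(M)/U_{i+1}(M)$ induced by $x\mapsto[v,x]$ has an image of length greater than $d$.
\end{itemize}
In case 2) let $C$ be the stabilizer in $K$ of $v$ modulo $U_{i+1}(M)$, and let $M_0=\ker\varphi$. Then $\ell(K:C)\le\ell(U_0(N))$ and
$$MC/M_0=(M/M_0)\rtimes(C/M_0),$$
where $M/M_0$ is isomorphic to $\varphi(M)$ as a $C$-module.
\end{lemma}

\begin{proof}
Suppose that 2) fails. For any $M$ and $i\ge1$, Lemma \ref{bilinear} applied to \eqref{pairing} gives a normal subgroup $M_1$ of $K$ with $M'\le M_1\le M$. As $U_i(M_1)\le[U_{i-1}(M),M_1]$, it satisfies
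$$\ell(M:M_1)+\ell(U_i(M_1))\le4d+\ell(U_{i+1}(M)).$$
Starting with $M=N$ and using this successively for $i=q-1,\dots,1$, we obtain 1). In case 2) the map $\varphi$ is $C$-equivariant and $C\cap M=M_0$. The index of $C$ is the size of an orbit in $U_{i-1}(M)/U_{i+1}(M)$. This gives the remaining assertions.
\end{proof}

\section{The action of a group of class $2$ on an abelian group}

Throughout this section $K$ is a $p$-group, $N$ is a normal subgroup of $K$ of class at most $2$, and $U$ is a $K$-module of length $u$. We look for subgroups of small index in $N$ which stabilize a short series of $U$.

\begin{lemma}\label{short}
The subgroup $N$ contains a normal subgroup $M$ of $K$ such that $\ell(N:M)\le2u$ and $[U,{}_9M]=0$.
\end{lemma}

\begin{proof}
Let $R$ be any normal subgroup of $K$. Lemma \ref{Thompson}, applied to the normal subgroup $UR$ of $U\rtimes K$, gives a normal subgroup $Y$ of class at most $2$ with $\ell(UR:Y)\le u+\ell(R')$. Put $R_1=R\cap Y$. Then $R_1$ is normal in $K$ and $[U,R_1]\le Y$, so that
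$$\ell(R:R_1)\le u+\ell(R')\quad\text{and}\quad[U,{}_3R_1]=0.$$

For $R=N'$ we obtain a normal subgroup $D\le N'$ of $K$ with $\ell(N':D)\le u$ and $[U,{}_3D]=0$. The group $K/D$ acts on the module $\bigoplus_i[U,{}_iD]/[U,{}_{i+1}D]$, which again has length $u$. Applying the same remark to this module and $R=N/D$, we obtain the required subgroup $M/D$.
\end{proof}

The index can be made arbitrarily small in comparison with $U$, at the expense of a longer series.

\begin{lemma}\label{tail}
For each $\delta>0$ there is a positive integer $q(\delta)$, depending only on $\delta$, such that $N$ contains a normal subgroup $M$ of $K$ with $\ell(N:M)\le\delta u$ and $[U,{}_{q(\delta)}M]=0$.
\end{lemma}

\begin{proof}
Fix an integer $k\ge72$. For subgroups $M$ of $N$ put $W(M)=M'$; if $N$ is abelian, we also allow the alternative reading $W(M)=M$. In either reading $W(N)$ is abelian. We claim that there is a normal subgroup $M\le N$ of $K$ with
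\begin{equation}\label{claim}
\ell(N:M)\le1152\,u/k\quad\text{and}\quad[U,{}_kW(M)]=0.
\end{equation}

Let $\lambda(M)$ be the least integer $j$ with $[U,{}_jW(M)]=0$, and suppose that $\lambda=\lambda(N)>k$. Put $U_j=[U,{}_jW(N)]$. There are more than $\lambda/288$ multiples $i$ of $72$ with $0\le i\le\lambda/4$, and for one of them $\ell(U_i/U_{i+72})\le288u/\lambda$. By Lemma \ref{short} there is a normal subgroup $N_1\le N$ of $K$ with
$$\ell(N:N_1)\le576\,u/\lambda\quad\text{and}\quad[U_i,{}_9N_1]\le U_{i+72}.$$

Let $I$ be the augmentation ideal of the commutative ring $\mathbb Z[W(N)]$, and let $J$ be the ideal generated by all $x-1$ with $x\in W(N_1)$. Then $U_j=UI^j$ and $U_iJ^9\le U_{i+72}$. Multiplying by powers of $I$ we get $U_jJ^9\le U_{j+72}$ for all $j\ge i$. Since also $UJ^i\le U_i$, it follows that
$$\lambda(N_1)\le i+9\lceil\lambda/72\rceil\le\lambda/4+\lambda/8+9\le\lambda/2.$$
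We repeat this step as long as the value of $\lambda$ exceeds $k$. The reciprocals of these values have sum less than $2/k$, and \eqref{claim} is proved.

The first reading of \eqref{claim} gives a subgroup $M_1$ with $[U,{}_kM_1']=0$. We apply the second reading to the abelian normal subgroup $M_1/M_1'$ of $K/M_1'$ and the module $\bigoplus_i[U,{}_iM_1']/[U,{}_{i+1}M_1']$. The result is a normal subgroup $M$ of $K$ with $\ell(N:M)\le2304u/k$ and $[U,{}_{k^2}M]=0$. It remains to take $k\ge2304/\delta$.
\end{proof}

\section{Abelian sections of finite $p$-groups}

The aim of this section is Theorem \ref{section}. If $S$ is isomorphic to a section of $G$, we call $\ell(G)-\ell(S)$ its colength. The main step is to lower $a_t$ by a fixed proportion on passing to a section of small colength. If this were impossible, we could build a section $U^{27}\rtimes K$ of $G$. Lemma \ref{short}, applied to $U$, would then take effect in all $27$ summands at once and produce too large an abelian section.

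We fix the absolute constants
$$q=q(1/10),\qquad\eta_1=\frac1{8(q+2)},\qquad\eta_{m+1}=\frac{\eta_m}{10q},\qquad\varepsilon=\frac{\eta_{27}}2 ,$$
and note that $\varepsilon<1/10$.

\begin{lemma}\label{drop}
Let $0<b\le t$ be real numbers and $G$ a $p$-group with $a_{114t}(G)\le b$. Then $G$ has a section $S$ of colength at most $114t$ with $a_t(S)\le(1-\varepsilon)b$.
\end{lemma}

\begin{proof}
Assume that there is no such section. If $X/Y$ is a section of colength at most $114t$ and $H/Y$ is normal in it, then $\ell(G:N_G(H))\le114t$. Hence
\begin{itemize}
\item[(a)] every normal subgroup $N$ of a section of colength at most $114t$ satisfies $\alpha(N)\le b$.
\end{itemize}
Our assumption, Lemma \ref{Thompson} and (a), applied to $N$ and to the abelian group $N'$, now give the following.
\begin{itemize}
\item[(b)] Every section $K$ of colength at most $113t$ has a subgroup $L$ with $\ell(K:L)\le t$ and a normal subgroup $N$ of $L$ of class at most $2$ such that $(1-\varepsilon)b<\alpha(N)\le b$ and $\ell(N')\le b$. In particular, $\ell(N)\le2b$.
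\end{itemize}
We shall prove the next statement for $m=1,\dots,27$ by induction.
\begin{itemize}
\item[(c)] The group $G$ has a section $U^m\rtimes K$ in which $K$ has colength at most $(4m+5)t$ and $U$ is a $K$-module with $\ell(U)\ge\eta_mb$.
\end{itemize}

{\em The case $m=1$.} Apply (b) to $G$ to obtain $L_1$ and $N_1$. The section $L_1/N_1$ has colength at most $3t$, and (b) applied to it gives $L_2/N_1$ and $N_2/N_1$. The group $L_2/N_1$ acts on $V=N_1/N_1'$, and $\ell(V)\le b$. By Lemma \ref{tail} there is a normal subgroup $R$ of $L_2$ with $N_1\le R\le N_2$, $\ell(N_2:R)\le b/10$ and $[V,{}_qR]=0$.

Put $T=L_2/N_1'$ and $X=R/N_1'$. Then $T$ has colength at most $3t$ and $X$ is normal in $T$. As $\gamma_3(X)\le V$, we have $\gamma_{q+3}(X)=1$. Moreover,
$$\tfrac{17}{10}b\le2(1-\varepsilon)b-\tfrac1{10}b\le\ell(X)\le3b.$$
We apply Lemma \ref{dichotomy} for lower central series to the subgroup $X$ of $T$, with $q+2$ in place of $q$ and $d=\eta_1b$. In case 1) there is a normal subgroup $M$ of $T$ with $\ell(X:M)+\ell(M')\le b/2$. Then $\alpha(M)\ge\ell(X)-b/2>b$, contrary to (a). So case 2) holds, and we take $U=M/M_0$ and $K=C/M_0$. The colength of $K$ is at most $3t+2\ell(X)\le9t$, as required.

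{\em The step from $m$ to $m+1$.} Let $m<27$, let $U^m\rtimes K$ be as in (c) and put $u=\ell(U)$. By (a) we have $u\le b$. Choose $L$ and $N$ in $K$ according to (b). Lemma \ref{tail} gives a normal subgroup $R\le N$ of $L$ with $\ell(N:R)\le u/10$ and $[U,{}_qR]=0$. We apply Lemma \ref{dichotomy} to the subgroup $R$ of $L$ and the module $U$, with $d=u/(10q)$.

In case 1) there is a normal subgroup $M$ of $L$ with $\ell(N:M)+\ell([U,M])\le u/2$. The subgroup $U^mM$ is normal in $U^mL$, and by \eqref{alpha}
\begin{align*}
\alpha(U^mM)&=\alpha(M)+m\,\ell(U/[U,M])\\
&\ge\alpha(N)-\ell(N:M)+u-\ell([U,M])>(1-\varepsilon)b+u/2\ge b.
\end{align*}
This contradicts (a).

So case 2) holds. With the notation of that case put $Z=[U,{}_{i+1}M]$ and $\varphi(M)=Y/Z$. Then $Y$ and $Z$ are $C$-invariant and $[Y,M]\le Z$. Hence $Y^mMC$ is a subgroup of $U^m\rtimes K$ with normal subgroup $Z^mM_0$. The factor group is
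$$\bigl((Y/Z)^m\times M/M_0\bigr)\rtimes(C/M_0)\;\cong\;(Y/Z)^{m+1}\rtimes(C/M_0).$$
Here $\ell(Y/Z)>d\ge\eta_{m+1}b$. The colength of $C/M_0$ exceeds that of $K$ by
$$\ell(K:L)+\ell(L:C)+\ell(M_0)\le t+u+2b\le4t.$$
This proves (c).

{\em The contradiction.} Let $U^{27}\rtimes K$ be as in (c) and put $u=\ell(U)$. The colength of $K$ is at most $113t$, so that we can choose $L$ and $N$ by (b) once more. By Lemma \ref{short} there is a normal subgroup $M\le N$ of $L$ with $\ell(N:M)\le2u$ and $[U,{}_9M]=0$. One of the $L$-submodules $V=[U,{}_iM]$ satisfies $\ell(V/[V,M])\ge u/9$. The section $V^{27}L$ has colength at most $114t$, and for its normal subgroup $V^{27}M$ we find
$$\alpha(V^{27}M)=\alpha(M)+27\,\ell(V/[V,M])\ge\alpha(N)-2u+3u>(1-\varepsilon)b+u>b.$$
This contradicts (a) and proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{section}]
Fix a positive integer $n$ with $(1-\varepsilon)^n\le1/12$ and put $c_1=4\cdot114^n$. We prove $\ell(G)\le c_1a(G)$ by induction on $|G|$. Let $G\ne1$, $b=a(G)$ and $t_j=114^{n-j}b$ for $0\le j\le n$.

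Starting with $S_0=G$, we construct sections $S_j$ of $G$ with $a_{t_j}(S_j)\le(1-\varepsilon)^jb$. If $j<n$ and $S_j$ is given, then Lemma \ref{drop}, with the numbers $(1-\varepsilon)^jb\le t_{j+1}$, yields a section $S_{j+1}$ of $S_j$ which has this property and satisfies $\ell(S_j)-\ell(S_{j+1})\le t_j$.

The last section $S_n$ has colength at most $2\cdot114^nb=c_1b/2$ in $G$. By Lemma \ref{normal},
$$a(S_n)\le6\,a_0(S_n)\le6\,a_{t_n}(S_n)\le b/2.$$
In particular $|S_n|<|G|$, and induction gives $\ell(S_n)\le c_1b/2$. Thus $\ell(G)\le c_1b$.
\end{proof}

\section{The product of two finite $p$-groups}

We now turn to factorized groups. The connection with the preceding sections is made by the following bound for linear groups.

\begin{theorem}\label{linear}
For each $\delta>0$ there is a number $c(\delta)$, independent of $p$ and $n$, such that every $p$-subgroup $P$ of $GL_n(p)$ satisfies $\ell(P)\le\delta n+c(\delta)\,r(P)$.
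\end{theorem}

\begin{proof}
By Theorem \ref{section} and Lemma \ref{Thompson}, the group $P$ has a subgroup $N$ of class at most $2$ with $\ell(P)\le c_1\ell(N)$. Put $e=q(\delta/c_1)$. Lemma \ref{tail}, applied with $K=N$ to the natural module, gives a subgroup $M$ with $\ell(N:M)\le\delta n/c_1$ and $(x-1)^e=0$ for all $x\in M$. Hence $x^{p^e}-1=(x-1)^{p^e}=0$. The abelian groups $M/M'$ and $M'$ thus have exponent at most $p^e$ and rank at most $r(P)$, so that $\ell(M)\le2e\,r(P)$. Therefore $c(\delta)=2c_1e$ has the required property.
\end{proof}

Put $c_2=2c(1/2)+2$. In the next theorem the factor $B$ enters only through $\nu(B)$, and with coefficient $1$. This is what makes the constant of Theorem \ref{Main} independent of the number of factors. The subgroup $A\cap BV$ in the proof comes from the usual factorizer of a normal subgroup (see \cite[Lemma 1.1.4]{AFG}).

\begin{theorem}\label{pgroups}
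Every finite $p$-group $G=AB$ satisfies $\nu(G)\le\nu(B)+c_2\,r(A)$.
\end{theorem}

\begin{proof}
Let $N$ be a normal subgroup of $G$; we have to bound $d(N)$. Neither $\nu$ nor $r$ increases under homomorphisms. Factoring out $\Phi(N)$, we may therefore suppose that $N=V$ is elementary abelian. The subgroup $V\cap B$ is normal in $BV$, and in particular $\ell(V\cap B)\le\nu(B)$. Put $\bar V=V/(V\cap B)$ and $n=\ell(\bar V)$. It remains to show that $n\le c_2r(A)$.

The subgroup $A_0=A\cap BV$ acts on $\bar V$ by conjugation, which we write on the left. For each $x\in A_0$ there is an element $y\in B$ with $xy\in V$. It is unique up to right multiplication by elements of $V\cap B$, so that the image $\theta(x)$ of $xy$ in $\bar V$ is well defined. Since $V$ is contained in the set $AB$, the map $\theta:A_0\to\bar V$ is surjective. The identity
$$(x_1x)(yy_1)=x_1(xy)x_1^{-1}\cdot x_1y_1$$
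shows that, in additive notation,
$$\theta(x_1x)=x_1\cdot\theta(x)+\theta(x_1)\quad\text{for all }x,x_1\in A_0.$$

Let $C$ be the kernel of the action of $A_0$ on $\bar V$. The restriction of $\theta$ to $C$ is a homomorphism into an elementary abelian group, so that $|\theta(C)|\le p^{r(A)}$. The image of each coset $x_1C$ has the same cardinality as $\theta(C)$. Hence $n\le\ell(A_0/C)+r(A)$. Now $A_0/C$ is a $p$-subgroup of $GL_n(p)$ of rank at most $r(A)$, and Theorem \ref{linear} gives
$$n\le n/2+c(1/2)\,r(A)+r(A).$$
Thus $n\le c_2r(A)$.
\end{proof}

Two known facts allow us to pass to arbitrary finite groups. First, if a finite group is the product of two subgroups, then one of its Sylow $p$-subgroups is the product of Sylow $p$-subgroups of the factors \cite[VI.4.6]{Hup}. Second, if all Sylow subgroups of a finite group can be generated by $d$ elements, then the group can be generated by $d+1$ elements (R.~M.~Guralnick \cite{Gur}, A.~Lucchini \cite{Luc}).

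\begin{proof}[Proof of Theorem \ref{Main}]
Let $s=r(A_1)+\dots+r(A_k)$. We may suppose that $s\ge1$. Put $G_0=1$ and $G_i=A_iG_{i-1}$. These are subgroups because the factors are pairwise permutable, and $G_k=G$.

Let $P_i$ be a Sylow $p$-subgroup of $G_i$. The first fact, the conjugacy of Sylow subgroups and Theorem \ref{pgroups} give $\nu(P_i)\le\nu(P_{i-1})+c_2r(A_i)$. Hence $\nu(P_k)\le c_2s$, and $r(P_k)\le18c_2s$ by Lemma \ref{normal}. This holds for every prime $p$. By the second fact every subgroup of $G$ is generated by at most $18c_2s+1$ elements. The theorem follows with $c=18c_2+1$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{Hol}]
Let $B$ be the image of $A$ under the projection of the holomorph onto $\operatorname{Aut}N$. Then $A\le NB$, and $B$ is a point stabilizer in $NB$. As $A$ is transitive, $NB=AB$. Since $r(B)\le r(A)$, Theorem \ref{Main} gives $r(N)\le r(AB)\le2c\,r(A)$. The last assertion follows because the multiplicative group of a skew brace is isomorphic to a regular subgroup of the holomorph of its additive group \cite{GV}.
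\end{proof}

\end{document}
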